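\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fI}{\mathfrak I}
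\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{Catenarity of integral Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic analytic group and $\cO$ the ring of integers of a finite extension of $\Q_p$. We prove that the Iwasawa algebra $\cO[[G]]$ is catenary, and we compute the length of its chains of prime ideals. No assumption is made on $p$ or on $G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. Let $G$ be a compact $p$-adic analytic group with Lie algebra $\fg$. Write $\cO G$ and $kG$ for its completed group algebras, and $KG=\cO G[1/p]$. A ring is \emph{catenary} if all saturated chains of prime ideals with the same two ends have the same length. Gabber proved this property for enveloping algebras of solvable Lie algebras (see \cite{GL}), and Letzter and Lorenz \cite{LL} for group algebras of polycyclic-by-finite groups. It fails for the enveloping algebra of $\mathfrak{sl}_3$. Building on Ardakov's work \cite{Ar2}, Woods \cite{Wo} showed that $kG$ is catenary when $p>2$ and $G$ is nilpotent-by-finite.

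The case of $\cO G$ is harder, because the primes which do not contain $p$ are much less understood. There are results for split semisimple groups \cite{AW} and for primitive ideals of nilpotent groups \cite{Jo} (see also \cite{JW}), but to our knowledge the catenarity of $\cO G$ was open even for $G$ nilpotent. Moreover, Gabber's method cannot apply as it stands: it shows that the dimension of the quotient drops by one between adjacent primes, and this is false for $\mathrm{SL}_2(\Z_p)$.

We correct the dimension as follows. For a finite-dimensional $\fg$-module $V$, let $\ell(V)$ be its length and put $\epsilon(V)=\dim_{\Q_p}V-\ell(V)$. For a prime $P$ of $\cO G$, let $\delta(P)$ be the canonical dimension of $\cO G/P$ (see \S\ref{subsection-dim}). Choose an open normal uniform subgroup $G_0$ and a minimal prime $P_0$ over $P\cap\cO G_0$. Let $\fd(P_0)$ be the ideal of those $u\in\fg$ such that $\exp(p^nu)$ tends to $1$ for the $p$-adic topology of $\cO G_0/P_0$. The integer
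\[d(P):=\delta(P)-\epsilon(\fg/\fd(P_0))\]
does not depend on the choices (\S\ref{subsection-uniform}). Call two primes $P\subsetneq P'$ \emph{adjacent} if no prime lies strictly between them.

\begin{theorem}\label{theorem-main}
Let $G$ be any compact $p$-adic analytic group. If $P\subsetneq P'$ are adjacent primes of $\cO G$, then $d(P)=d(P')+1$. In particular, $\cO G$ is catenary.
\end{theorem}

Thus $d(P)$ is the length of every saturated chain from $P$ to a maximal ideal.

\begin{corollary}\label{cor-intro}
(i) Every maximal chain of primes of $\cO G$ has length $\ell(\fg)+1$.

(ii) The ring $KG$ is catenary. So is $R[[G]]$, for every commutative complete Noetherian local ring $R$ with finite residue field of characteristic $p$.
\end{corollary}

For example, if $G$ is open in $\GL_n(\cO_F)$ with $n\geq2$, the length in (i) is $[F:\Q_p]+2$.

The proof rests on control theorems, which say that a prime ideal is generated inside the Iwasawa algebra of a suitable normal subgroup. They are auxiliary here, and we prove them because we know no published reference in the generality we need. Several of the ideas are borrowed. The use of high $p$-th powers and of Moore determinants comes from \cite{AWZ} and \cite{Ar2}, and is close to Chai's rigidity theorem \cite{Ch}. Corollary \ref{cor-central} is a variant of a control theorem of Jones \cite[\S3]{Jo}. Lemma \ref{lemma-Gabber} is Gabber's argument, and the passage to a subgroup of finite index uses the theory of Lorenz and Passman, as in \cite{LL} and \cite{Wo}.

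\medskip

Section \ref{section-prep} collects general facts. In \S\ref{section-modp} we treat the primes containing $p$, and in \S\ref{section-integral} we pass to characteristic zero. Theorem \ref{theorem-main} is proved in \S\ref{section-chains}. The appendix (\S\ref{section-appendix}) gives an example which explains the shape of Theorem \ref{theorem-second}.

\section{Ring theoretic preparation}\label{section-prep}

Ideals are two-sided, and modules are finitely generated right modules, unless otherwise stated. We use the same letter for an element of $G$ and its image in a quotient of $\cO G$. For an ideal $I$ put $I^\dagger=\{g\in G: g-1\in I\}$; we call $I$ \emph{faithful} if $I^\dagger=1$. One-sided ideals of $\cO G$ are closed. Hence a one-sided ideal of $\cO G$ or $KG$ which is stable under conjugation by $G$ is two-sided. We use Goldie's theorems freely.

\subsection{Normal subgroups}\label{subsection-uniform}

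\begin{lemma}\label{lemma-subring}
Let $A$ be a prime quotient of $\cO G$ or $KG$, and $R$ a Noetherian subring stable under conjugation by $G$. Then $R$ is semiprime, $G$ permutes its minimal primes transitively, and regular elements of $R$ are regular in $A$.
\end{lemma}
\begin{proof}
If $I,J$ are non-zero $G$-stable ideals of $R$, then $IA$ and $JA$ are two-sided, so $IJA=IA\cdot JA\neq0$. This gives the first two assertions. By the Ore condition, the $a\in A$ such that $ca=0$ for some regular $c\in R$ form a right ideal, which is killed by a single such $c$. It is $G$-stable, hence two-sided, hence zero. Finally, in a prime Noetherian ring an element with zero right annihilator is regular.
\end{proof}

So if $P$ is prime and $N$ is a closed normal subgroup, $P\cap\cO N$ is the intersection of a finite $G$-orbit of primes, with open stabilizers. We call them the \emph{components} of $P$ in $\cO N$.

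Assume now that $G$ is uniform. Let $L\subset\fg$ be its Lie lattice and $u\mapsto e^u$ the bijection $L\ra G$ (see \cite[Ch. 4 and 9]{DDMS}). We have $G^{p^n}=\exp(p^nL)$ and
\begin{equation}\label{equation-BCH}
e^{p^ru}e^{p^rv}\in e^{p^r(u+v)}G^{p^{2r}}\qquad(u,v\in L).
\end{equation}
Every ideal $\fn$ of $\fg$ is $G$-stable, and $N=\exp(\fn\cap L)$ is a normal subgroup such that $N$ and $G/N$ are uniform and $N\cap G^{p^n}=N^{p^n}$. Such subgroups are called \emph{isolated}. The center $\fz$ and the second center $\fz_2$ of $\fg$ give the first two terms $Z\subseteq Z_2$ of the upper central series of $G$.

If $P$ is a faithful prime, so is each component $P_1$. Indeed, the Lie algebra of $P_1^\dagger$ is an ideal, so it is the same for all components, so it is zero. If $\overline P$ is a prime containing $\varpi$, then $\overline P^\dagger$ is isolated, because in characteristic $p$ a finite normal $p$-subgroup gives a nilpotent ideal.

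For any prime $P$, let $D(P)$ be the intersection of the $\overline P^\dagger$ over all primes $\overline P\supseteq(P,\varpi)$. It is isolated, and $D(P)-1$ generates a nilpotent ideal modulo $(P,\varpi)$. Hence its Lie algebra is the ideal $\fd(P)$ of the introduction. Clearly $\fd(P)$ increases with $P$. By the Artin--Rees lemma for the element $p$, it does not change if we replace $P$ by a component in an open normal uniform subgroup, or by a prime lying over $P$ after a finite extension of $K$. In particular the function $d$ is well defined.

\subsection{The Artin--Rees property}

\begin{lemma}\label{lemma-AR}
Let $G$ be uniform, $N$ isolated and $\fI=\ker(\cO G\ra k[[G/N]])$. For modules $M'\subseteq M$ there is $c$ such that $M'\cap M\fI^{n+c}\subseteq M'\fI^n$ for all $n$. Each $M\fI^n/M\fI^{n+1}$ is a quotient of a finite sum of copies of $M/M\fI$.
\end{lemma}
\begin{proof}
Let $n_1,\dots,n_s$ generate $N$. The $\fI$-adic graded ring is generated over $k[[G/N]]$ by the symbols $\pi,X_i$ of $\varpi,n_i-1$. These commute with $k[[G/N]]$ because $[G,N]\subseteq N^p$, which gives the second assertion. As $N$ is uniform, $[X_i,X_j]\in\sum_lk\pi X_l$, so the graded ring is Noetherian. The filtration is complete, so its Rees ring is Noetherian \cite[Ch. II, \S2]{LvO}. This gives the first assertion.
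\end{proof}

Taking $N=G$, the lemma applies to the maximal ideal $\fm$. Let $A$ be a quotient of $\cO G$, and put $\|a\|=2^{-n}$ for $a\in\fm^nA\setminus\fm^{n+1}A$. For an injective homomorphism $\phi$ from a right ideal of $A$ to $A$, we obtain $\kappa>0$ with $\|\phi(a)\|\geq\kappa\|a\|$. In particular, for $c\in A$ regular there is $\kappa_c>0$ such that
\begin{equation}\label{equation-kappa}
\|ca\|\geq\kappa_c\|a\|\qquad(a\in A).
\end{equation}

\subsection{Measures and control}

Let $Y$ be a profinite set and $M$ an $\cO G$-module. An $M$-valued \emph{measure} on $Y$ is a finitely additive function $m$ from clopen subsets to $M$. For continuous $f:Y\ra\cO G$, the integral $\int dm\,f\in M$ is the limit of the Riemann sums $\sum m(U_i)f(y_i)$.

View $\mu\in\cO G$ as an $\cO$-valued measure on $G$, so that it can be multiplied by the characteristic function $1_U$ of a clopen set. Given $A=\cO G/P$, let $\tilde\mu(U)\in A$ be the image of $1_U\mu$. Then $\int d\tilde\mu\,f=\int xf(x)\,d\mu(x)$ in $A$. In particular,
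\begin{equation}\label{equation-basic}
\int d\tilde\mu(x)\,x^{-1}ax=0\qquad(\mu\in P,\ a\in A).
\end{equation}

A closed subgroup $H$ \emph{controls} an ideal $I$ if $I=(I\cap\cO H)\cO G$. By \cite[Thm. A]{Ar1}, this holds if and only if $H$ contains the intersection $I^\chi$ of the open subgroups which control $I$; this intersection is normal. Equivalently, $1_UI\subseteq I$ for every clopen $U$ with $U=UH$.

\subsection{Dimension}\label{subsection-dim}

The ring $\cO G$ is Auslander--Gorenstein (\cite{Ve}, \cite{AB2}). The canonical dimension of a module $M$ is $\delta(M)=\dim G+1-j(M)$, where $j(M)$ is the least $j$ with $\mathrm{Ext}^j_{\cO G}(M,\cO G)\neq0$; thus $\delta(0)=-\infty$. We call $M$ \emph{pure} if all its non-zero submodules have dimension $\delta(M)$. We recall the following standard facts (see \cite{Ve}, \cite[\S5]{AB1}, \cite{BE}).
\begin{enumerate}
\item[(D1)] We have $\delta(M)=\max(\delta(M'),\delta(M/M'))$ for $M'\subseteq M$. If $\phi$ is an injective endomorphism of $M\neq0$, then $\delta(M/\phi M)<\delta(M)$.
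\item[(D2)] Dimension and purity are unchanged by restriction to an open subgroup. If $G$ is pro-$p$, then $\delta(M)$ is the degree of growth of the length of $M/M\fm^n$.
\item[(D3)] For $H$ closed in $G$, the exact functor $-\otimes_{\cO H}\cO G$ preserves purity and raises dimension by $\dim G-\dim H$.
\item[(D4)] (Gabber's maximality principle, \cite[Thm. 1.14]{BE}.) Let $M\subseteq M_\infty$, where $M_\infty$ is a union of pure modules of dimension $\delta$. Among the finitely generated $M'\subseteq M_\infty$ containing $M$ with $\delta(M'/M)\leq\delta-2$, there is a largest one.
\end{enumerate}

It follows that $\cO G/P$ is pure for $P$ prime, and so is $\cO N/(P\cap\cO N)$ for $N$ normal. Also $P\subsetneq Q$ implies $\delta(Q)<\delta(P)$, and $P$ has the same dimension as its components in an open normal subgroup. We note two consequences of (D2). First, for ideals $I_2\subseteq I_1$, the dimension of $I_1/I_2$ is the same on the left and on the right: by Lemma \ref{lemma-AR}, both are computed by the filtration induced from the ring. Second, if $G$ is pro-$p$, $N$ is normal and $\cO G/I$ is finite over $\cO N$, then
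\begin{equation}\label{equation-finite}
\delta(\cO G/I)=\delta(\cO N/(I\cap\cO N)),
\end{equation}
because the maximal ideal of $\cO N$ generates an open ideal of $\cO G/I$.

\begin{lemma}\label{lemma-pure}
If $\cO G/J$ is pure and $Q$ is a minimal prime over $J$, then $\delta(Q)=\delta(\cO G/J)$.
\end{lemma}
\begin{proof}
In $\cO G/J$, take a shortest product of minimal primes which is zero. It involves $Q$, so there are ideals $I_1,I_2$ with $I_1QI_2=0\neq I_1I_2$. The right module $I_1I_2$ is a quotient of a finite sum of copies of $I_2/QI_2$. The dimension of the latter, computed on the left, is at most $\delta(Q)$. We conclude by purity.
\end{proof}

\begin{lemma}\label{lemma-inequality}
Let $G$ be uniform, $Q$ a prime, and $C$ an isolated subgroup with Lie algebra $\fc$. Then
\[\delta(Q)\leq\delta\bigl(\cO G/(Q\cap\cO C)\cO G\bigr)-\dim\bigl((\fc+\fd(Q))/\fc\bigr).\]
\end{lemma}
\begin{proof}
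Put $B=\cO C/(Q\cap\cO C)$ and $D=D(Q)$. By (D3), the right side is $\delta(B)+\dim G/CD$. The ring $\cO G/(Q,\varpi)$ has the same dimension as its quotient by the nilpotent ideal generated by $D-1$. In this quotient, the image of $\cO[[CD]]$ is a quotient of $B/\varpi B$. Hence
\[\delta(\cO G/(Q,\varpi))\leq\delta(B/\varpi B)+\dim G/CD.\]
If $\varpi\in Q$ we are done. Otherwise $\varpi$ is regular in $\cO G/Q$ and in $B$, and reduction modulo $\varpi$ lowers both dimensions by exactly one.
\end{proof}

\section{Mod $p$ results}\label{section-modp}

In this section $G$ is uniform. Until Theorem \ref{theorem-modp}, we fix a faithful prime $P$ of $kG$ and put $A=kG/P$.

\subsection{High $p$-th powers}

For $u\in L$ put $\beta_r(u)=e^{p^ru}-1=(e^u-1)^{p^r}\in A$, and let $\rho(u)=\lim_r\|\beta_r(u)\|^{1/p^r}$ be the spectral radius of $e^u-1$. Then $\rho(u)\leq1/2$ and $\rho(pu)=\rho(u)^p$.

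If $u\neq0$, then $\rho(u)>0$. Indeed, $b=e^u-1$ is not nilpotent, as $P$ is faithful. For $n$ large, left multiplication by $b$ is injective on $b^nA$. Hence $\|b^{n+j}\|\geq\kappa^j\|b^n\|$ for some $\kappa>0$ and all $j$.

By (\ref{equation-BCH}),
\begin{equation}\label{equation-beta}
\|\beta_r(u+v)-\beta_r(u)-\beta_r(v)-\beta_r(u)\beta_r(v)\|\leq2^{-p^{2r}}.
\end{equation}
Also $\|\beta_r(tu)\|\leq\|\beta_r(u)\|$ for $t\in\Z_p$. So for $u$ in the $\Z_p$-span of $u_1,\dots,u_s$ we have
\begin{equation}\label{equation-uniform}
\|\beta_r(u)\|\leq\max\bigl(\|\beta_r(u_1)\|,\dots,\|\beta_r(u_s)\|,2^{-p^{2r}}\bigr).
\end{equation}
In particular the sets $\{\rho<t\}$, $t>0$, are submodules of $L$. Their intersection is zero, so by compactness one of them lies in $pL$. Since $\rho\leq2^{-p^j}$ on $p^jL$, we can fix $G_*=G^{p^j}$ such that
\begin{equation}\label{equation-Gstar}
\rho(\Ad(g)u-u)<\rho(u)\qquad(g\in G_*,\ 0\neq u\in L).
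\end{equation}

\begin{lemma}\label{lemma-Frobenius}
Let $L_1$ be a non-zero submodule of $L$. There exist a non-zero linear form $\lambda:L_1\ra\F_p$ and a left ideal $J$ of $A$, normalized by $G_*$ and containing no regular element, with the following property. If $m$ is an $A$-valued measure on $L_1$ such that $\|\int dm\,\beta_r\|\leq2^{-p^{2r}}$ for all $r$, then $\int dm\,\lambda\in J$.
\end{lemma}
\begin{proof}
Let $\rho_0$ be the maximum of $\rho$ on $L_1$. Then $V=L_1/\{u\in L_1:\rho(u)<\rho_0\}$ is a non-zero $\F_p$-vector space. Let $\mathcal G_n$ be the group of sequences $(a_r)$ in $A$ with $\limsup\|a_r\|^{1/p^r}\leq\rho_0^n$, modulo those for which the inequality is strict. Then $\mathcal G=\bigoplus_{n\geq0}\mathcal G_n$ is a graded ring, containing $A$ as constant sequences in degree $0$. By (\ref{equation-kappa}), left multiplication by a regular element of $A$ is injective on $\mathcal G$. The shift $(a_r)\mapsto(a_{r+1})$ defines a ring endomorphism of $\mathcal G$, which sends $\mathcal G_n$ to $\mathcal G_{pn}$ and fixes $A$.

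By (\ref{equation-beta}), $u\mapsto(\beta_r(u))_r$ induces a linear map $\beta:V\ra\mathcal G_1$ whose values commute with each other. By (\ref{equation-Gstar}) they also commute with $G_*$. The shift sends $\beta(v)$ to $\beta(v)^p$, and $\beta(v)$ is not nilpotent if $v\neq0$.

The commutative Noetherian ring $\F_p[\beta(V)]$ therefore has a minimal prime $\mathfrak p$ which does not contain $\beta(V)$. It is the annihilator of some element $s$ of this ring. Choose a basis $v_1,\dots,v_t$ of $V$ such that $v_{n+1},\dots,v_t$ span $\beta^{-1}(\mathfrak p)$; thus $n\geq1$. Let $\lambda_i$ be the dual basis. The Moore determinant $\Delta=\det(\beta(v_i)^{p^{j-1}})_{1\leq i,j\leq n}$ is a product of non-trivial $\F_p$-combinations of $\beta(v_1),\dots,\beta(v_n)$. So $\Delta\notin\mathfrak p$, and $s\Delta\neq0$. Let $J$ be the left annihilator of $s\Delta$ in $A$, and $\lambda=\lambda_1$.

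Given $m$, put $c_i=\int dm\,\lambda_i$. The estimates (\ref{equation-beta}) and (\ref{equation-uniform}) are uniform on $L_1$, so the hypothesis on $m$ says that $\sum_ic_i\beta(v_i)=0$ in $\mathcal G_1$. Shifting $j$ times and multiplying by $s$, we get $\sum_{i\leq n}c_is\beta(v_i)^{p^j}=0$ for all $j\geq0$. By Cramer's rule $c_1s\Delta=0$.
\end{proof}

\subsection{Independence of homomorphisms}

The next statement is a continuous form of Artin's lemma on characters. The device of a minimal closed set is taken from \cite{Ra}. By the \emph{fibres} of a family $\cF$ of maps on $Y$, we mean the fibres of $y\mapsto(f(y))_{f\in\cF}$.

\begin{proposition}\label{prop-independence}
Let $G'$ be $G$ or $G_*$, and $A'$ the image of $kG'$ in $A$. Assume that either $G'=G$ and $A$ is a domain, or $G'=G_*$ and $A'$ is prime. Let $\cF$ be a group of continuous maps from a profinite set $Y$ to $G'$, and $m$ an $A'$-valued measure on $Y$ with $\int dm\,f=0$ for all $f\in\cF$. Then $m(U)=0$ for every clopen $U$ which is a union of fibres of $\cF$.
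\end{proposition}
\begin{proof}
Note first that $J\cap A'=0$ for any $J$ as in Lemma \ref{lemma-Frobenius}. This is clear if $A$ is a domain. In the other case $J\cap A'$ is an ideal of $A'$, which has no regular element by Lemma \ref{lemma-subring}.

Pushing $m$ forward, we may assume that $\cF$ separates points. Suppose $\eta=\|m(U)\|>0$. For $Y'\subseteq Y$ closed, let $\cM(Y')$ be the compact group of $A'$-valued measures supported on $Y'$ which kill $\cF$. By compactness and Zorn's lemma, there is a minimal $Y'$ such that $\|m'(U)\|\geq\eta$ for some $m'\in\cM(Y')$. It has at least two points, because $1\in\cF$.

Fix $y_0\in Y'$ and put $\psi_f(y)=\log f(y)-\log f(y_0)$ for $y\in Y'$. Let $L_1\neq0$ be the span of the values of all the $\psi_f$, and take $\lambda$ as in Lemma \ref{lemma-Frobenius}. Choose $f$ such that $\lambda\circ\psi_f$ is not zero, hence not constant. For $m'\in\cM(Y')$ we have $\int dm'\,(f^{p^r}f(y_0)^{-p^r}-1)=0$. By (\ref{equation-BCH}), the lemma applies to the push-forward of $m'$ by $\psi_f$, and gives $\int dm'\,(\lambda\circ\psi_f)=0$.

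As $\cF$ is a group, we may replace $m'$ by $m'f'$ here, for any $f'\in\cF$. Hence $\cM(Y')$ is stable under multiplication by $\lambda\circ\psi_f$, and so under the characteristic functions of its level sets. By the ultrametric inequality, one of these level sets contradicts the minimality of $Y'$.
\end{proof}

\begin{theorem}\label{theorem-modp}
A faithful prime $P$ of $kG$ is controlled by $Z$, and $kG/P$ is a domain.
\end{theorem}
\begin{proof}
We argue by induction on the Goldie rank of $A$, for all uniform groups at once. We claim that $P\cap kG_*$ is controlled by $Z\cap G_*$. If it is prime, apply Proposition \ref{prop-independence} to $Y=G_*$, to the maps $x\mapsto x^{-1}gx$ ($g\in G_*$), and to the measures $\tilde\mu$ ($\mu\in P\cap kG_*$), using (\ref{equation-basic}). If it is not prime, its components are faithful and have smaller Goldie rank, since by Lemma \ref{lemma-subring} the product of their rings of fractions embeds in that of $A$. So the claim holds by induction.

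Let $\fq=P\cap kZ$. The ring $A_1=kG/\fq kG$ is a domain, as it is for any prime $\fq$ of $kZ$ by \cite[Thm. 8.6]{Ar2}. It is finite over the image $A_1'$ of $kG_*$. So a non-zero $b\in A_1$ satisfies a relation $b^n=\sum_{i<n}b^ic_i$ with $c_i\in A_1'$. Cancelling powers of $b$, we see that $bA_1\cap A_1'\neq0$. By the claim the image of $P$ meets $A_1'$ trivially, so $P=\fq kG$.
\end{proof}

\begin{corollary}\label{cor-Hom}
Let $P\subseteq\overline P$ be primes of $\cO G$ with $\varpi\in\overline P$, and $M$ a non-zero torsion-free $\cO G/P$-module. Then $\Hom_{\cO G}(M,\cO G/\overline P)\neq0$.
\end{corollary}
\begin{proof}
Put $\overline A=\cO G/\overline P$. Call a module \emph{small} if none of its submodules has a non-zero map to $\overline A$. Small modules are stable under subquotients and extensions. Let $\fI$ be attached to $N=\overline P^\dagger$ as in Lemma \ref{lemma-AR}.

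If $M/M\fI$ is small, so is $M$. Indeed, by Lemma \ref{lemma-AR} all the $M/M\fI^n$ are small, and for $M'\subseteq M$ the module $M'/M'\fI$ is a subquotient of one of them. By Theorem \ref{theorem-modp}, the ideal $\overline P/\fI$ is generated by central elements, so it also satisfies the conclusions of Lemma \ref{lemma-AR}. Hence, by the same argument, $M/M\fI$ is small if $M/M\overline P$ is.

If $\Hom(M,\overline A)=0$, then $M/M\overline P$ is a torsion $\overline A$-module, hence small. So $M$ is small. This is absurd, since $\cO G/P$ embeds in a finite sum of copies of $M$.
\end{proof}

\section{Integral results}\label{section-integral}

\subsection{A first control theorem}

\begin{theorem}\label{theorem-first}
Let $G$ be compact $p$-adic analytic and $G_0$ an open normal uniform subgroup. Let $P$ be a prime of $\cO G$ such that $P_0=P\cap\cO G_0$ is prime. Then $P$ is controlled by the kernel of the adjoint action of $G$ on $\fg/\fd(P_0)$.
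\end{theorem}
\begin{proof}
Let $\overline P\supseteq(P_0,\varpi)$ be a prime of $\cO G_0$. Let $N=\overline P^\dagger$, with Lie algebra $\fn$, and let $\fI\subseteq\cO G_0$ be as in Lemma \ref{lemma-AR}. Since $\fd(P_0)$ is the intersection of these $\fn$, it suffices to show that $P$ is controlled by the subgroup $C=\{c\in G:(\Ad(c)-1)\fg\subseteq\fn\}$.

Let $M$ be the $\cO G_0$-submodule of $A=\cO G/P$ generated by the $\tilde\mu(U)$, for $\mu\in P$ and $U=UC$ clopen. Assume $M\neq0$. It is torsion-free over $\cO G_0/P_0$ by Lemma \ref{lemma-subring}. So Corollary \ref{cor-Hom} gives a non-zero map $\phi:M\ra\cO G_0/\overline P$. Choose $n$ with $M\cap A\fI^n\subseteq M\fI$, and a continuous section $s:G/C\ra G$.

Let $\mu\in P$, and let $m$ be the push-forward of $\tilde\mu$ to $G/C$; it takes values in $M$. For $g\in G_0^{p^n}$ and $x\in G$, the elements $x^{-1}gx$ and $s(xC)^{-1}gs(xC)$ agree modulo $N\cap G_0^{p^n}=N^{p^n}$. So their difference lies in $\fI^n$, and (\ref{equation-basic}) gives
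\[\int dm(y)\,s(y)^{-1}gs(y)\in M\cap A\fI^n\subseteq\ker\phi.\]
The maps $y\mapsto s(y)^{-1}gs(y)N$, for $g\in G_0^{p^n}$, form a group of maps $G/C\ra G_0/N$ which separates points. By Theorem \ref{theorem-modp} and Proposition \ref{prop-independence}, applied to $G_0/N$, we get $\phi\circ m=0$. Thus $\phi=0$, a contradiction.
\end{proof}

\subsection{Commutative coefficients}

In this subsection $H$ is uniform, $Q$ is a prime of $\cO H$, and $B=\cO H/Q$. We use Kaplansky's theorem \cite{Ka}: over a complete non-archimedean field, a unital algebra of continuous functions on a profinite set is dense if it separates points. The seminorm below is constructed in the spirit of \cite[\S1.2]{Be}.

\begin{proposition}\label{prop-SW}
Let $R$ be a commutative subring of $B$ whose non-zero elements are regular in $B$. Let $\cF$ be a multiplicative monoid of continuous maps $H\ra R$, whose fibres are the cosets of a closed normal subgroup $H'$. If $\int d\tilde\mu\,f=0$ for all $\mu\in Q$ and $f\in\cF$, then $H'$ controls $Q$.
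\end{proposition}
\begin{proof}
Let $\mathcal S$ be the set of $\nu:B\ra[0,1]$ such that $\nu(1)=1$ and
\[\nu(a+b)\leq\max(\nu(a),\nu(b)),\qquad\nu(ab)\leq\|a\|\nu(b),\qquad\nu(cb)\geq\kappa_c\nu(b)\]
for all $a,b$ and all regular $c$. It is compact for pointwise convergence, and contains $\|\cdot\|$.

\medskip
\textbf{Claim}: \textit{some $\nu\in\mathcal S$ satisfies $\nu(br)=\nu(b)\nu(r)$ for all $b\in B$ and $r\in R$.}
\medskip

Let $\nu\in\mathcal S$ and $0\neq r\in R$, and put $t=\limsup\nu(r^n)^{1/n}\geq\kappa_r$. For $\eta>0$ choose $l$ with $\eta\,\nu(r^l)t^{-l}\geq2^{-\eta l}$, and put
\[\nu'(b)=\sup_{n\geq0}\nu(br^n)t^{-n}2^{-\eta|n-l|},\qquad\nu_\eta=\nu'/\nu'(1).\]
The supremum is finite, and $\nu_\eta\in\mathcal S$. The term $n=0$ is at most $\eta\nu'(1)$. Shifting $n$ by one gives
\[\nu_\eta(br)\leq2^\eta t\,\nu_\eta(b),\qquad\nu_\eta(b)\leq\max\bigl(\eta,\,2^\eta t^{-1}\nu_\eta(br)\bigr).\]
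So a cluster point of the $\nu_\eta$, as $\eta\ra0$, satisfies the required identity for this $r$. Since $R$ is commutative, it also satisfies it for every element of $R$ for which $\nu$ did. The claim follows by compactness.

The restriction $|\cdot|$ of this $\nu$ to $R$ is an absolute value, and $\nu\leq\|\cdot\|$ is continuous. Let $U=UH'$ be clopen and $\eta>0$. Apply Kaplansky's theorem over the completed fraction field of $R$, approximate the coefficients and clear denominators. We get $0\neq r\in R$ and an $R$-linear combination $f$ of elements of $\cF$ with $|r1_U-f|\leq\eta|r|$ on $H$. For $\mu\in Q$ it follows that
\[\nu(\tilde\mu(U))\,|r|=\nu\Bigl(\int d\tilde\mu\,(r1_U-f)\Bigr)\leq\eta|r|.\]
Hence $\nu$ vanishes on the left ideal generated by all these $\tilde\mu(U)$. This ideal is two-sided, as $H'$ is normal, and it contains no regular element. So it is zero.
\end{proof}

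\begin{corollary}\label{cor-central}
Let $Z'$ be a closed central subgroup of $H$ with $Z'\cap Q^\dagger=1$. Let $\Gamma$ be a group of automorphisms of $H$ which preserve $Q$ and act trivially on $Z'$ and on $H/Z'$. Then $H^\Gamma$ controls $Q$.
\end{corollary}
\begin{proof}
The maps $f_\gamma(x)=x^{-1}\gamma(x)$ form a group of homomorphisms $H\ra Z'$ with common kernel $H^\Gamma$. For $\mu\in Q$, the integral $\int d\tilde\mu\,f_\gamma$ is the image of $\gamma(\mu)\in Q$. Apply Proposition \ref{prop-SW} with $R$ the center of $B$.
\end{proof}

\begin{corollary}\label{cor-Z2}
Let $G$ be uniform and $P$ a prime of $\cO G$ with $P^\dagger\cap Z=1$. Then $Z$ controls $P\cap\cO Z_2$.
\end{corollary}
\begin{proof}
Apply Corollary \ref{cor-central} to each component of $P$ in $\cO Z_2$, with $Z'=Z$ and $\Gamma$ its stabilizer in $G$.
\end{proof}

\subsection{A second control theorem}

\begin{theorem}\label{theorem-second}
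Let $G$ be uniform and $P$ a faithful prime of $\cO G$. Put $\fb(P)=[\fg,[\fg,\fd(P)]]$. Then the $\fg$-module $\fb(P)$ has no trivial composition factor, and $P$ is controlled by the isolated subgroup with Lie algebra $\fb(P)\oplus\fz_2$.
\end{theorem}

If $\varpi\in P$, this follows from Theorem \ref{theorem-modp}. So we assume $\varpi\notin P$ for the rest of this section. We may enlarge $K$, replacing $P$ by a prime lying over it, since a subgroup which controls the new prime controls $P$. We may thus assume that a Levi subalgebra of $\fg_K=\fg\otimes K$ is split, and that the radical acts on $\fg_K$ by triangular matrices.

Let $\fh$ be the Lie algebra of $P^\chi$ and $H$ the corresponding isolated subgroup. Put $\fd=\fd(P)$ and $D=D(P)$. Then $[\fg,\fh]\subseteq\fd$ by Theorem \ref{theorem-first}. The proper ideal $(P,\varpi)$ is controlled by $H$ and contains $D^{p^n}-1$ for $n$ large. Hence $\fd\subseteq\fh$, and $D^{p^n}-1$ lies in $(P\cap\cO H)+\varpi\cO H$.

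Let $Q$ be a component of $P$ in $\cO H$, and $B=\cO H/Q$. Then $Q$ is faithful and $B$ has no $p$-torsion. We record three properties.
\begin{enumerate}
\item[(a)] \emph{Every subgroup which controls $Q$ is open in $H$.} Indeed, the Lie algebra of $Q^\chi$ is an ideal of $\fg$. The corresponding isolated subgroup controls all the conjugates of $Q$, hence it controls $P$.
\item[(b)] \emph{If $H'\subseteq H$ is closed and $H'D$ is open in $H$, then $B$ is finite over $\cO H'$.} Indeed, $B/\varpi B$ is a quotient of $k[[H/D^{p^n}]]$.
\item[(c)] For $n$ large, $D^{p^n}$ maps to $1+p^2B$, continuously for the $p$-adic topology. So $\iota(u)=p^{-n}\log(e^{p^nu})$, $n\gg0$, defines an injective homomorphism of Lie algebras $\iota:\fd\ra B[1/p]$. It is equivariant for the stabilizer of $Q$. We extend it $K$-linearly to $\fd_K$.
\end{enumerate}

\begin{lemma}\label{lemma-reductive}
The Lie algebra $\fh$ is reductive.
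\end{lemma}
\begin{proof}
Let $\fr$ be the radical of $\fh$ and $\fs$ a Levi subalgebra. Both $\fs$ and $[\fh,\fr]$ lie in $\fd$. Let $E_1$ be the $K$-span of $\iota([\fh,\fr])$, and $E_0$ its subspace of $\fh$-invariants, which is central in $B[1/p]$. We claim that $E_1=E_0$. If not, choose an $\fh_K$-submodule $E$ of $E_1$ containing $E_0$, with $E/E_0$ simple.

Assume first that $E$ is commutative. The algebra $K[E]$ is a union of finite-dimensional representations of $H$, on which the action is the exponential of that of $\fh$. Its minimal primes are stable under an open subgroup, hence under $\fh$, hence under $H$. By Lemma \ref{lemma-subring}, it is a domain whose non-zero elements are regular in $B[1/p]$. By (\ref{equation-basic}), Proposition \ref{prop-SW} applies to $R=K[E]\cap B$ and the maps $x\mapsto x^{-1}rx$, $r\in R$. So the centralizer of $E$ controls $Q$. By (a) we get $E=E_0$, a contradiction.

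Thus $E$ is not commutative, and its center is $E_0$ by simplicity. In particular $\dim E/E_0\geq2$. Now $\fr$ acts on $E/E_0$ by scalars. So $[E,E]\subseteq E_0$, and $\fs$ acts non-trivially on $E$. Choose $t\in\fs_K$ and an eigenvector $v\in E$ of $t$ with eigenvalue $\alpha\neq0$. Choose $v'\in E$ with $z=[v',v]\neq0$. Then $z$ is central and $\ad(v')^nv^n=n!\,z^n\neq0$. So $v^n\neq0$, and $\ad\,\iota(t)$ has all the eigenvalues $n\alpha$ on $B[1/p]$.

On the other hand, let $H'$ be the centralizer of $\fs$ in $H$. Since $\fh=\fh^{\fs}+[\fs,\fh]$, property (b) shows that $B[1/p]$ is a Noetherian $KH'$-module. Its endomorphism $\ad\,\iota(t)$ therefore has only finitely many eigenvalues in $K$. This contradiction proves the claim.

Hence $[\fh,\fr]$ is central in $\fh$. Corollary \ref{cor-central} now applies to the conjugation action of $\exp(\fr\cap L)$, with $Z'$ the center of $H$. By (a), $\fr$ is central in $\fh$.
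\end{proof}

Write $\fh=\fs\oplus\fa$, with $\fs$ semisimple and $\fa$ the center. Both are ideals of $\fg$.

\begin{lemma}\label{lemma-nilpotent}
Let $\fx\subseteq\fa$ be an ideal of $\fg$ with $\fx+\fd=\fh$. If $\xi\in\fg_K$ acts nilpotently on $\fx_K$, then $\iota([\xi,[\fg,\fx]])=0$.
\end{lemma}
\begin{proof}
For $\zeta\in\fg$ and $n$ large, $\gamma=e^{p^n\zeta}$ stabilizes $Q$. It acts trivially on $B/p^2B$, because $H/D$ is central in $G/D$. So $p^{-n}$ times the logarithm of its action is a derivation $\partial_\zeta$ of $B[1/p]$. We have
\[\partial_\zeta\,\iota(u)=\iota([\zeta,u])\quad(u\in\fd),\qquad\partial_\zeta\,e^a=e^a\iota([\zeta,a])\quad(a\in\fa\cap L).\]
A suitable $K$-linear combination $\partial$ of such derivations satisfies these formulas with $\zeta=\xi$.

Let $R$ be the center of $B$ and $F$ its fraction field, on which $\partial$ acts. Let $S\subseteq F$ be the $K$-algebra generated by $\iota([\fg,\fx])$. Then $\partial$ is locally nilpotent on $S$. Suppose it is not zero on $S$. Choose $s\in S$ with $\partial s\neq0=\partial^2s$, and put $t=s/\partial s$, so that $\partial t=1$. Every $a\in S$ then has a primitive in $F$, namely $\sum_{j\geq0}(-1)^jt^{j+1}\partial^ja/(j+1)!$.

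By (b), we may choose a closed subgroup $X\subseteq\exp(\fx\cap L)$ of minimal rank such that $R$ is finite over $\cO X$. The map $kX\ra R/\varpi R$ is injective. Indeed, a non-zero element of its kernel would survive under some surjection $X\ra\Z_p$, and by Nakayama's lemma we could replace $X$ by the kernel of this surjection. Hence $\cO X\subseteq R$, and $F$ is finite over the fraction field $F_0$ of $\cO X$.

Let $x_1,\dots,x_l$ be a basis of $X$. The commuting derivations $\partial_i=x_i\,\partial/\partial x_i$ extend uniquely to $F$. Put $u_i=x_i^{-1}\partial x_i\in S$. Then $\partial=\sum u_i\partial_i$, first on $\cO X$ by continuity, and then on $F$. Choose $f_i\in F$ with $\partial f_i=u_i$. Consider the de Rham complex of $F$ with basis $\omega_i=dx_i/x_i$, where $df=\sum(\partial_if)\omega_i$. The $l$ closed forms $\omega_i-df_i$ all vanish on $\partial\neq0$, so their exterior product is zero. Expanding it, we see that $\omega_1\wedge\dots\wedge\omega_l$ is exact. Taking traces, we obtain
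\[1=\partial_1g_1+\dots+\partial_lg_l,\qquad g_i\in F_0.\]

Let $V_n$ be the localization of $\cO[[X^{p^n}]]$ at $(\varpi)$, and choose $c$ with $p^cg_i\in V_0$ for all $i$. We have $V_0=\bigoplus_{x\in X/X^{p^n}}xV_n$. Each summand is stable under the $\partial_i$, and $\partial_iV_n\subseteq p^nV_n$. Projecting the identity to the summand $V_n$ gives $p^c\in p^nV_n$ for every $n$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-second}]
Put $\fa'=[\fg,\fa]$. The space $[\fg,\fg]_K$ is spanned by $\ad$-nilpotent elements. By Lemma \ref{lemma-nilpotent} with $\fx=\fa$, and the injectivity of $\iota$ on $\fd$, it follows that $[\fg,\fg]$ centralizes $\fa'$.

Let $\xi\in\fg$ centralize $\fa'$; we show that it centralizes $\fa$. Subtracting an element of $\fs$, we may assume that $\xi$ centralizes $\fs$, so that $[\xi,\fh]\subseteq\fa'$. Then Corollary \ref{cor-central} applies to the group generated by $e^{p^n\xi}$, $n\gg0$, with $Z'=\exp(\fa'\cap L)$. We conclude by (a).

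So $\fg$ acts on $\fa$ through an abelian quotient. We get a Fitting decomposition $\fa=\fy\oplus\fv$, where $\fg$ acts nilpotently on $\fy$, and $\fv$ has no trivial composition factor. Since $\fs\oplus\fv\subseteq[\fg,\fh]\subseteq\fd$, Lemma \ref{lemma-nilpotent} applies to $\fx=\fy$ and every $\xi\in\fg$. It gives $\fy\subseteq\fz_2$. From $\fs\oplus\fv\subseteq\fd\subseteq\fs\oplus\fv\oplus\fy$ we deduce $\fb(P)=\fs\oplus\fv$, and so $\fh\subseteq\fb(P)\oplus\fz_2$.
\end{proof}

\section{Chains of prime ideals}\label{section-chains}

\subsection{Primes with the same central part}

In this subsection $G$ is uniform and $P$ is a faithful prime. Put $\fb=\fb(P)$. Let $\fc/\fd(P)$ be the center of $\fg/\fd(P)$, and $C$ the isolated subgroup with Lie algebra $\fc$. It controls $P$ by Theorem \ref{theorem-first}. All the composition factors of $\fc/\fb$ are trivial.

\begin{proposition}\label{prop-between}
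Let $Q\supsetneq P$ be a prime with $Q\cap\cO Z=P\cap\cO Z$. There exist a simple submodule $W$ of $(\fc+\fd(Q))/\fc$ and a prime $Q_1$ with $P\subsetneq Q_1\subseteq Q$, such that $\delta(Q_1)=\delta(P)-\dim W$.
\end{proposition}
\begin{proof}
By Corollary \ref{cor-Z2}, we have $Q\cap\cO Z_2=P\cap\cO Z_2$. Let $\delta_2$ be the dimension of the quotient of $\cO Z_2$ by this ideal. Let $H$ be the isolated subgroup with Lie algebra $\fb\oplus\fz_2$. It controls $P$, and $\fb\subseteq\fd(P)$. So, as in (b) above, $\cO H/(P\cap\cO H)$ is finite over $\cO Z_2$. By (\ref{equation-finite}) and (D3),
\begin{equation}\label{equation-deltaP}
\delta(P)=\delta_2+\dim\fg-\dim\fz_2-\dim\fb.
\end{equation}

We look for an ideal $\fb_1$ with $\fb\subset\fb_1\subseteq\fd(Q)$ and the following two properties. The module $W=\fb_1/\fb$ is simple and non-trivial. The ring $\cO H_1/(Q\cap\cO H_1)$ is finite over $\cO Z_2$, where $H_1$ is the isolated subgroup with Lie algebra $\fb_1\oplus\fz_2$.

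If $Q$ is faithful, the first paragraph applies to $Q$ as well. As $\delta(Q)<\delta(P)$, formula (\ref{equation-deltaP}) gives $\fb(Q)\supsetneq\fb$. Any $\fb_1\subseteq\fb(Q)$ with $\fb_1/\fb$ simple will do.

If $Q$ is not faithful, let $\fn$ be a minimal ideal of $\fg$ inside the Lie algebra of $Q^\dagger$. It is not central, since $Q^\dagger\cap Z=1$. It is not contained in $\fb$ either. Otherwise $Q\cap\cO H$ would be a $G$-stable ideal strictly containing $P\cap\cO H$. It would lie in no component of $P$, and so define a quotient of smaller dimension. But both quotients have dimension $\delta_2$ by (\ref{equation-finite}). We take $\fb_1=\fb\oplus\fn$.

In both cases $\fb_1\cap\fc=\fb$, so $W$ embeds in $(\fc+\fd(Q))/\fc$. The ideal $J=(Q\cap\cO H_1)\cO G$ contains $P$. By (\ref{equation-finite}), (D3) and (\ref{equation-deltaP}), the module $\cO G/J$ is pure of dimension $\delta(P)-\dim W$. By Lemma \ref{lemma-pure}, we can take for $Q_1$ any minimal prime over $J$ contained in $Q$.
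\end{proof}

\begin{corollary}\label{cor-meets}
If $J\supsetneq P$ is an ideal controlled by $C$, then $J\cap\cO Z\neq P\cap\cO Z$.
\end{corollary}
\begin{proof}
Otherwise there are primes $Q\supseteq J$ with $Q\cap\cO Z=P\cap\cO Z$. Choose one with $\delta(Q)$ maximal. It is minimal over $J'=(Q\cap\cO C)\cO G$, because $J'\supseteq J$. So $\delta(Q)=\delta(\cO G/J')$ by (D3) and Lemma \ref{lemma-pure}. Lemma \ref{lemma-inequality} gives $\fd(Q)\subseteq\fc$, which contradicts Proposition \ref{prop-between}.
\end{proof}

\subsection{Two reductions}

From now on $G$ is any compact $p$-adic analytic group, and $G_0$ is an open normal uniform subgroup. We fix adjacent primes $P\subsetneq P'$ of $\cO G$ and put $A=\cO G/P$.

\begin{lemma}\label{lemma-Gabber}
If $P'/P$ contains a non-zero central element $c$, then $\delta(P')=\delta(P)-1$.
\end{lemma}
\begin{proof}
By (D4), let $\widetilde A\subseteq A[1/c]$ be the largest finitely generated right module containing $A$ with $\delta(\widetilde A/A)\leq\delta(P)-2$. By maximality it is a bimodule, and $\widetilde A/c\widetilde A$ is pure of dimension $\delta(P)-1$. Let $J$ be the right annihilator of $\widetilde A/c\widetilde A$; it contains $c$.

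We have $\widetilde A\subseteq c^{-n}A$ for some $n$. So $\widetilde A$ is finitely generated on the left, and $A/J$ embeds in a finite sum of copies of $\widetilde A/c\widetilde A$. Moreover $J^{n+1}\subseteq c^{n+1}\widetilde A\subseteq cA$, so $P'/P$ contains $J$. By adjacency it is minimal over $J$, and Lemma \ref{lemma-pure} applies.
\end{proof}

\begin{lemma}\label{lemma-reduction}
Let $P_0$ be a component of $P$ in $\cO G_0$, and $G_1$ its stabilizer. There are adjacent primes $P_1\subsetneq P_1'$ of $\cO G_1$ with $P_1\cap\cO G_0=P_0$, $d(P_1)=d(P)$ and $d(P_1')=d(P')$.
\end{lemma}
\begin{proof}
For an ideal $I$ of $\cO G_1$, let $I^G$ be the right annihilator of $\cO G/I\cO G$. Then $I^GJ^G\subseteq(IJ)^G$. We use two theorems of Lorenz and Passman.
\begin{enumerate}
\item[(i)] We have $P=P_1^G$ for some prime $P_1$ of $\cO G_1$ with $P_1\cap\cO G_0=P_0$ \cite{LP1}.
\item[(ii)] Let $S=\sum_{i=1}^nRx_i$ be a ring extension with $Rx_i=x_iR$, and $I_0$ an ideal of $R$ with $I_0x_i=x_iI_0$. For $s\in I_0S$, some power of $s$ is a sum of monomials in $s$ and elements of $I_0$, each having at least one factor in $I_0$ \cite{LP2}.
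\end{enumerate}

Let $P_1'\supseteq P_1$ be maximal among the ideals $I$ with $I^G\subseteq P'$; it is prime. Put $I_0=P'\cap\cO G_0$. The left $\cO G_1/P_1'$-module $\cO G/P_1'\cO G$ is free on a set of coset representatives. So the right action embeds $\cO G/P_1'^G$ in a matrix ring $S$ over $\cO G_1/P_1'$. We apply (ii) with $R$ the image of $\cO G_0$, the $x_i$ being the matrix units multiplied by representatives of $G_1/G_0$. The ideal $(P_1'+I_0\cO G_1)^G$ maps into $I_0S$. So it is nil modulo $P'$, hence contained in $P'$. By maximality, $I_0\subseteq P_1'$.

Conversely, the intersection of the $G$-conjugates of $P_1'\cap\cO G_0$ lies in $P_1'^G\subseteq P'$. So it equals $I_0$, and the components of $P_1'$ in $\cO G_0$ are components of $P'$. Thus $\delta$ and $d$ take the same values on $P_1'$ and $P'$, as they do on $P_1$ and $P$.

Finally, suppose $P_1\subsetneq Q\subsetneq P_1'$ with $Q$ prime. The ring $\cO G/Q^G$ embeds in a finite sum of copies of $\cO G/Q\cO G$, so it is pure of dimension $\delta(Q)$. By Lemma \ref{lemma-pure}, a minimal prime over $Q^G$ contained in $P'$ would lie strictly between $P$ and $P'$.
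\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
We argue by induction on $\dim G$. By Lemma \ref{lemma-reduction}, we may assume that $P_0=P\cap\cO G_0$ is prime. If it is not faithful, we pass to $G/P_0^\dagger$, which has smaller dimension; this does not change $d$. So assume that $P_0$ is faithful.

Let $P_0'$ be a component of $P'$ in $\cO G_0$; it strictly contains $P_0$. Let $C$ be the kernel of the action of $G$ on $\fg/\fd(P_0)$, and $\fc$ its Lie algebra. Put $C_0=C\cap G_0$ and $V=(\fc+\fd(P_0'))/\fc$. Since $\fg$ acts trivially on $\fc/\fd(P_0)$, we have
\begin{equation}\label{equation-d}
d(P)-d(P')=\delta(P)-\delta(P')-\epsilon(V).
\end{equation}
As $C_0$ controls $P_0$, Lemma \ref{lemma-inequality} gives
\begin{equation}\label{equation-V}
\dim V\leq\delta(P)-\delta(P').
\end{equation}

If $P'/P$ contains a non-zero central element, then $\delta(P)-\delta(P')=1$ by Lemma \ref{lemma-Gabber}. So $\dim V\leq1$ and $\epsilon(V)=0$, and we are done.

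Assume that it contains none. Let $A_0=\cO G_0/P_0$, and let $R\subseteq A_0$ be the image of the Iwasawa algebra of the center of $G_0$. The finite group $G/G_0$ acts on the domain $R$. Let $\Sigma$ be the set of non-zero invariants; it is central in $A$ and disjoint from $P'/P$. Taking norms, we see that every non-zero ideal of $R$ meets $\Sigma$. Hence $P_0'/P_0$ meets $R$ trivially, and Proposition \ref{prop-between} applies to $P_0\subsetneq P_0'$. It gives a simple submodule $W\subseteq V$ and a prime $Q_1$ with $P_0\subsetneq Q_1\subseteq P_0'$ and $\delta(Q_1)=\delta(P)-\dim W$.

We claim that $A\Sigma^{-1}$ is a free right $A_0\Sigma^{-1}$-module. Let $g_1,\dots,g_n$ represent $G/G_0$. The submodules $\sum_{j\leq i}g_jA_0$ filter $A$, with quotients $\cO G_0/J_i$, where
\[J_i=\Bigl\{a\in\cO G_0:\ g_ia\in P+\sum_{j<i}g_j\cO G_0\Bigr\}.\]
Each $J_i$ is an ideal containing $P_0$. By Theorem \ref{theorem-first}, $C$ controls $P$. So for $U=UC_0$ clopen in $G_0$, we may multiply the relation defining $J_i$ by the characteristic function of $g_iUC$. This gives $1_UJ_i\subseteq J_i$, that is, $C_0$ controls $J_i$. By Corollary \ref{cor-meets}, either $J_i=P_0$ or $J_i/P_0$ meets $\Sigma$. The claim follows.

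Let $I\subseteq A_0$ be the intersection of the $G$-conjugates of $Q_1/P_0$. Let $J$ be the kernel of $A\ra(A/AI)\Sigma^{-1}$. It is a non-zero ideal contained in $P'/P$, so $P'/P$ is minimal over it. The elements of $\Sigma$ are regular in $A_0/I$. By the claim, $A/J$ therefore embeds in a free $A_0/I$-module, so it is pure of dimension $\delta(Q_1)$. Lemma \ref{lemma-pure} gives $\delta(P)-\delta(P')=\dim W$. By (\ref{equation-V}) we get $V=W$. Hence $\epsilon(V)=\dim W-1$, and (\ref{equation-d}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro}]
(i) A maximal ideal $P$ has finite index, so $\delta(P)=0$, $\fd(P_0)=\fg$ and $d(P)=0$. A minimal prime $P$ has $\delta(P)=\dim G+1$ by Lemma \ref{lemma-pure}. So $P_0=0$, $\fd(P_0)=0$ and $d(P)=\ell(\fg)+1$.

(ii) The primes of $KG$ correspond to the primes of $\cO G$ not containing $p$. The ring $R[[G]]$ is a quotient of $\cO[[\Z_p^n\times G]]$ for suitable $\cO$ and $n$.
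\end{proof}

\section{Appendix}\label{section-appendix}

In contrast with Theorem \ref{theorem-modp}, a faithful prime of $\cO G$ need not be controlled by the center, even if $G$ is solvable (compare \cite[\S1]{Jo}). The following example also shows that, in Theorem \ref{theorem-second}, the ideal $\fb(P)$ need not be semisimple, and $\fz_2$ cannot be replaced by $\fz$. It is not used above.

Let $G$ be the uniform group whose Lie lattice has a basis $\xi,v,y,z$, the only non-zero brackets being $[\xi,v]=p^4v$ and $[\xi,y]=p^2z$. Let $X$ be the abelian subgroup attached to $v,y,z$. Put $Y=1+T$ and define $\cO X\ra\cO[[T]]$ by
\[e^y\mapsto Y,\qquad e^z\mapsto\exp(p^2),\qquad e^v\mapsto\exp(p^2Y).\]
This map is injective on $X$, as one sees by taking logarithmic derivatives. It carries conjugation by $e^\xi$ to the substitution $Y\mapsto\exp(p^4)Y$. So its kernel $\fq$ is $G$-stable, and $P=\fq\cO G$ is a faithful ideal.

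The quotient $\cO G/P$ is $\cO G'/(e^z-\exp(p^2))$, where $G'$ is the Heisenberg group attached to $\xi,y,z$. It is a domain, being $\cO$-flat and $p$-adically separated with reduction $k[[\Z_p^2]]$. So $P$ is prime, with $\delta(P)=3$, $\fd(P)=\Q_pv\oplus\Q_pz$ and $\fb(P)=\Q_pv$. If the subgroup attached to $v,z$ controlled $P$, then by (D3) its Iwasawa algebra would have a one-dimensional image in $\cO[[T]]$. This image would be finite over $\cO$, whereas $\exp(p^2Y)$ is not constant.

\end{document}
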